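\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\T{\mathbb T}\def\E{\mathbb E}
\def\<{\langle}\def\>{\rangle}
\def\pa{\partial}\def\na{\nabla}\def\ga{\gamma}\def\ep{\varepsilon}\def\ls{\lesssim}
\def\cL{\mathcal L}\def\cT{\mathcal T}\def\cE{\mathcal E}\def\cN{\mathcal N}
\def\cD{\mathcal D}\def\cY{\mathcal Y}\def\cG{\mathcal G}\def\cC{\mathcal C}
\def\sn{\mathsf s}\def\cs{\mathsf c}\def\tn{\mathsf t}
\def\fe{\mathfrak e}\def\fm{\mathfrak m}\def\one{\mathbf 1}
\newcommand{\step}[1]{\smallskip\noindent\underline{\it #1}}

\begin{document}

\title[Failure of the propagation of moments]{Moments are not propagated by the inhomogeneous Boltzmann equation}
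\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Boltzmann equation on the three-dimensional torus admits no a priori estimate of any velocity moment of order $k>2$ in terms of the entropy and a Gaussian moment of the initial datum. This is true for smooth solutions, for arbitrarily short times, and for data arbitrarily close to the global Maxwellian in relative entropy. Moreover, for a generic datum with finite entropy and a finite Gaussian moment, all these moments are unbounded on every interval $(0,\bar t)$, for every DiPerna--Lions solution. The results cover hard spheres and all inverse power laws, with or without angular cutoff. The proof follows an explicit implosion which moves a fixed part of the energy into a vanishing part of the mass.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This article asks whether the velocity moments of a solution of the Boltzmann equation can be bounded from its initial moments and entropy, as they can when the solution does not depend on $x$. The equation is
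\begin{equation}\label{B}
\pa_tF+v\cdot\na_xF=Q(F,F),\qquad x\in\T^3=(\R/\mathbb Z)^3,\quad v\in\R^3,
\end{equation}
where $F\ge0$ and
\[
Q(G,F)=\int_{\R^3}\int_{\mathbb S^2}B\,(G_*'F'-G_*F)\,d\sigma dv_*,\qquad
v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma .
\]
Let $\theta$ be the angle between $\sigma$ and $v-v_*$. We assume the following.
\begin{itemize}
\item[\bf(A1)] $B=|v-v_*|^\ga b(\cos\theta)$ with $-3<\ga\le1$.
\item[\bf(A2)] After the usual symmetrization, $b$ is supported in $\theta\le\pi/2$. There it satisfies $\mathcal K^{-1}\le b\le\mathcal K\theta^{-2-2s}$ for some $0<s<1$ and $\mathcal K>0$.
\item[\bf(A3)] $\ga+2s\le2$.
\end{itemize}

\begin{rmk}
The angular singularity is allowed but not required. Thus hard spheres, cutoff hard and soft potentials with $b$ bounded below, and all inverse power laws ($\ga=1-4s$) are included. Assumption {\bf(A3)} is used only for weak solutions.
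\end{rmk}

\subsection{Basic properties and the moment problem}
Smooth solutions conserve mass, momentum and energy, and $\iint F\log F$ decreases. We write $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and
\[
m_k(t)=\iint F(t,x,v)\<v\>^k\,dxdv .
\]
A bound on $m_k$ for one $k>2$ would give conservation of energy for weak solutions. A bound for one $k>3$ would give the local conservation laws. Villani \cite[Chapter 2, Section 2]{Vil} wrote that in the inhomogeneous case ``there is absolutely no clue of how to get such estimates. This would be a major breakthrough in the theory''. The problem is recalled in \cite{IMS}.

\subsection{Brief review of previous results}

\noindent$\bullet$ {\it The homogeneous equation.} Povzner's inequality propagates polynomial moments and, for hard potentials, exponential ones. See \cite{Des,Bob,Fou} and the survey \cite{Vil}.

\smallskip\noindent$\bullet$ {\it Inhomogeneous solutions with pointwise control in $x$.} Near $\mu$, moments are propagated for hard spheres \cite{GMM}. Cao, He and Ji \cite{CHJ} proved this for non-cutoff soft potentials, for polynomial and exponential moments, under smallness in a weighted $H^2_xL^2_v$ space. For large data, Imbert, Mouhot and Silvestre \cite{IMS} propagate polynomial decay under pointwise bounds on the hydrodynamic fields, and Golding, Henderson and Silvestre \cite{GHS} do so under a weighted $L^\infty$ condition. Zhu \cite{Zhu} obtained unconditional bounds for hard spheres in one space dimension.

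\smallskip\noindent$\bullet$ {\it Weak solutions and ill-posedness.} Global weak solutions are due to DiPerna and Lions \cite{DL} with cutoff, and to Alexandre and Villani \cite{AV} without. Nonuniqueness for hard spheres is the subject of the preprint \cite{OAI}. The ill-posedness results \cite{CH,CGSZ} concern uniform continuity of the flow in $H^r_x$, $r<1$, and rest on norm deflation. For the BGK model, instantaneous loss of exponential weights is shown in \cite{LPY}.

\smallskip\noindent$\bullet$ {\it Implosions.} Self-similar Euler implosions give singularities of the Landau equation \cite{BCG} and of the cutoff Boltzmann equation \cite{JSW} when $\sqrt3<\ga\le2$. The known isentropic profiles cannot be used in this way when $\ga\le1$, see \cite{GHS}.

\smallskip
To our knowledge the moment problem was open for every kernel satisfying {\bf(A1)}--{\bf(A3)}. We answer it in the negative for all of them.

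\subsection{Basic notation and function spaces}
We set $\<v\>=(1+|v|^2)^{1/2}$. The spaces $L^p_l$ and $H^j_l$ carry the weight $\<v\>^l$. They refer to $v$ or to $(x,v)$ according to the function. We also use
\[
|g|_K=\max_{|\alpha|\le2}\sup_v\<v\>^K|\pa_v^\alpha g|,\qquad \|h\|_*=\|\<v\>^3h\|_{H^{-4}_v},
\]
the second norm being taken in $L^2_x$ if $h$ depends on $x$. We put
\[
\cL_gh=Q(g,h)+Q(h,g),\qquad I_g(G)=\int\phi\,\cL_g(G\phi)\,dv,\qquad [\phi]=\phi'+\phi_*'-\phi-\phi_* .
\]
The quantity $I_g(G)$ is linear in $g$ and in $G$, and quadratic in a function $\phi$ which will be clear from the context. We write $\phi=\phi^0+\phi^\perp$, where $\phi^0$ is the projection in $L^2(\mu)$ on the span of $1,v,|v|^2$. A function has {\it zero moments} if its integrals against $1,v,|v|^2$ vanish. A {\it smooth solution} is nonnegative and $C^\infty$, and all its derivatives decay rapidly in $v$, uniformly in $(t,x)$.

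\subsection{Initial data, weak solutions and main results}

\begin{defi}
$X$ is the set of nonnegative functions on $\T^3\times\R^3$ with
\[
\|F\|_X=\|e^{|v|^2/4}F\|_{L^1}+\|F\|_{L\log L}<\infty,
\]
where the last norm is the Luxemburg norm for $t\log(1+t)$.
\end{defi}
This is a complete metric space. A sequence $G_i\ge0$ tends to zero in $X$ exactly when $\iint G_i(e^{|v|^2/4}+\log(1+G_i))\to0$. The nonnegative $C_c^\infty$ functions that vanish near $x=0$ are dense.

\begin{defi}
If $\int b\,d\sigma<\infty$, a {\rm weak solution} is any renormalized solution in the sense of \cite{DL} with $m_2(t)\le m_2(0)$. Otherwise, a weak solution is any weak $L^1$ limit, locally in time and along a subsequence, of weak solutions with the same datum for the kernels $B\one_{\theta\ge1/n}$.
\end{defi}
Every $F_0\in X$ has a global weak solution by \cite{DL} and the entropy bound. Passing to the limit in a cutoff is also how solutions are constructed in \cite{AV}.

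Fix a continuous function $\Omega\ge0$ with $\Omega(r)/(r^2\log r)\to\infty$ as $r\to\infty$.

\begin{thm}[{\bf No a priori moment estimate}]\label{T1}
Assume {\bf(A1)}, {\bf(A2)} and let $F_0\in X$. There are times $t_i\to0$ and smooth solutions $F_i$ of \eqref{B} on $[0,t_i]$ such that $F_i(0)\in C_c^\infty$,
\[
\|F_i(0)-F_0\|_X\to0,\qquad\text{and}\qquad \iint F_i(t_i)\,\Omega(|v|)\,dxdv\to\infty .
\]
\end{thm}

\begin{thm}[{\bf Generic instantaneous loss of moments}]\label{T2}
Assume {\bf(A1)}--{\bf(A3)}. There are $k_1=k_1(B)$ and a dense $G_\delta$ subset of $X$ with the following property. For every datum in this set, every weak solution $F$ and every $\bar t>0$,
\[
\operatorname*{ess\,sup}_{0<t<\bar t}\iint F(t)\,\Omega(|v|)\,dxdv=\infty,\qquad \int_0^{\bar t}m_{k_1}(t)\,dt=\infty .
\]
\end{thm}

\begin{rmk}
With $\Omega(r)=r^2\log^2(2+r)$, the assertions about $\Omega$ apply to all $m_k$, $k>2$, at once. The threshold $2$ is sharp because $m_2$ is bounded. We do not prove loss of energy, nor blow-up from a fixed smooth datum.
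\end{rmk}

\subsubsection{Comment on the mechanism}
A gas at rest in a harmonic potential may have any radial temperature profile. A projective change of variables turns it into a free, homogeneously contracting Euler flow. Such flows go back to Kidder \cite{Kid}, and the symmetry is used in \cite{Ser}. We take a core of temperature $V^2$ and density of order $V^{-2}$, inside a cloud of temperature one. Before a contraction by the factor $V$, all velocities are of order one. Afterwards a fixed part of the energy has speed $V$.

A cloud of mass $\fm$ and size $(\ep\fm)^{1/2}$ has Knudsen number $\ep$, but its entropy is only of order $\fm\log(1/\ep)$. We justify the flow with $V$ a small negative power of $\ep$. The gain in moments is then a power of $V$, while the cost in entropy is $\log V$.

\subsubsection{Comment on the stability proof}
We use a Hilbert expansion, as Caflisch \cite{Caf} did. The result of Guo, Jang and Jiang \cite{GJJ} needs a temperature ratio below two. For the non-cutoff equation see Duan and Li \cite{DuL}. Here the ratio tends to infinity, there is vacuum, and the constants must be polynomial in $V$. Two devices deal with this.

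First, the energy is $\iint Th^2/G$, where $T$ is the temperature and $G$ is the sum of a nearly Maxwellian core and a polynomial tail. A weight with a Gaussian core and a polynomial tail was introduced in \cite{JSW} for cutoff very hard potentials, and the treatment of the tail is in the spirit of \cite{GMM,CHJ}. Our weight is a sum and $I_F(G)$ is linear in $G$, so the two parts are estimated separately and uniformly in the cutoff.

Second, this energy still grows at the rate $V\log V$, because the velocity perturbation transports the background entropy. We cancel that term by adding an entropy wave which solves a heat equation.

\subsubsection{Comment on the perturbative theory}
One may take $F_0=\mu$ in Theorem \ref{T1}. Remark \ref{Sob} shows in addition that high moments inflate from data converging to $\mu$ in $H^r_xL^2_l$, for any $r<1/2$ and any $l$. So the regularity in $x$ assumed in \cite{CHJ} cannot simply be dropped.

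\subsection{Organization of the paper}
Section 2 contains the collision estimates. Section 3 constructs the implosion and proves its linear stability. Section 4 proves the theorems. The Appendix proves two auxiliary lemmas.

\section{Analysis of the collision operator}
Write $r=|v-v_*|$, and let $\sn,\cs,\tn$ be the sine, cosine and tangent of $\theta/2$. We work with the kernels
\begin{equation}\label{tr}
\Phi(r)\,b\,\one_{\theta\ge1/n'},\qquad \Phi(r)=\min(r^\ga,n),\qquad n,n'\in[n_0,\infty],
\end{equation}
where $n_0$ is a large constant. All constants are independent of $n$ and $n'$. Let $d\beta=2\pi b\one_{\theta\ge1/n'}\sin\theta\,d\theta$, and let $\E$ be the average over the azimuth of $\sigma$, a unit vector $\omega\perp v-v_*$. Derivatives in $v$ obey the Leibniz rule for $Q$, by translation invariance.

\subsection{Changes of variables}
We use the changes of variables of \cite{ADVW} in the following form. Fix $\theta$. Let $\bar v,\bar v_*$ be built from $(v,v_*,\omega)$ in a way that commutes with translations, rotations and dilations, so that $|\bar v-\bar v_*|=\lambda r$ with $\lambda>0$ constant. By these invariances,
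\begin{equation}\label{cv}
\E\iint\Psi(\bar v,\bar v_*)\,dvdv_*=\lambda^{-3}\iint\Psi(v,v_*)\,dvdv_* .
\end{equation}
For points of the segments $[v,v']$ and $[v_*,v_*']$ we have $\cs\le\lambda\le1$. For the pair $(v,v')$ we have $\lambda=\sn$. Given $v'$ and $v_*$, the vector $v-v'$ is orthogonal to $v'-v_*$ and has length $\tn|v'-v_*|$. Hence
\begin{equation}\label{Qf}
Q(g,h)(v)=\int d\beta\int g_*\Phi(r)\big\{J\,\E h(v+\tn r\omega)-h(v)\big\}dv_*,\qquad J=\frac{\Phi(r/\cs)}{\cs^3\Phi(r)}\in[1,\cs^{-4}].
\end{equation}
In particular $|Q(g,1)|\ls\int|g_*|r^\ga dv_*$. We often use that if $v_1,v_2$ are at comparable distances from $v_3$, then $\<v_1\>\ls\<v_2\>\<v_3\>$.

\subsection{Upper bounds}
\begin{lem}\label{up}
For each $l\ge0$ there are $K,C$ such that the following hold for $0<\delta<1$.

{\rm(i)} $\|Q(h,g)\|_{L^2_l}\le C|g|_K\|h\|_{L^2_K}$, \ $\|Q(g,h)\|_*+\|Q(h,g)\|_*\le C|g|_K\|h\|_{L^2_8}$, and
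\[
\|Q(g,h)\|_{L^2_l}\le|g|_K\big(\delta\|h\|_{H^2}+C\delta^{-C}\|h\|_{L^2_K}\big).
\]

{\rm(ii)} The kernel $\cC_{g,h}=\int B(g_*'h'-g_*h)d\sigma$ is bounded by $Cr^\ga\<r\>^2\max_{|\alpha|\le2}\sup|\pa^\alpha(g\otimes h)|$, where the supremum is over pairs with the same energy as $(v_*,v)$. In particular $|\cC_{g,h}|\le C|g|_K|h|_K\,r^\ga\<v\>^{-l}\<v_*\>^{-l}$.

{\rm(iii)} Let $\pa$ be a first order derivative in $(x,v)$ with constant coefficients. Suppose that $W$, $\pa W$ and their $v$-derivatives up to order two are bounded by $A\<v\>^l$, and that $|g|_K+|\pa g|_K\le A$ for all $x$. Then
\[
\Big|\iint W\,Q(g,h)\,\pa h\,dxdv\Big|\le A^2\big(\delta\|(\pa h,\na_vh)\|_{L^2}^2+C\delta^{-C}\|h\|_{L^2_K}^2\big).
\]
\end{lem}
\begin{proof}
Fix $s'\in(s,1)$, so that $\int\theta^{2s'}d\beta\le C$.

(i) Since $\E\omega=0$, the braces in \eqref{Qf} are bounded by
\[
C\theta^2\Big(|h(v)|+r^2\int_0^1\E|\na^2h(v+t\tn r\omega)|\,dt\Big).
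\]
With the roles of $g$ and $h$ exchanged, this gives $|Q(h,g)|\ls|g|_K\<v\>^{-l-3}\int r^\ga\<v_*\>^{l+7}|h_*|dv_*$. The first bound follows from Young's inequality.

Let $Q_\theta$ be the $d\beta$-integrand in \eqref{Qf}. Cauchy--Schwarz and \eqref{cv} give
\[
\|Q_\theta(g,h)\|_{L^2_{-3}}\ls\theta^2|g|_K\|h\|_{H^2},\qquad \|Q_\theta(g,h)\|_{L^2_{l'}}\ls|g|_K\|h\|_{L^2_K}
\]
for any fixed $l'$ and large $K$. By H\"older's inequality, $\|Q_\theta(g,h)\|_{L^2_l}\ls\theta^{2s'}|g|_K\|h\|_{H^2}^{s'}\|h\|_{L^2_K}^{1-s'}$. This gives the last bound.

For the norm $\|\cdot\|_*$, test against $\psi$ with $|\na^j\psi|\ls\<v\>^3$ for $j\le2$, and use $|\int B(\psi'-\psi)d\sigma|\ls r^\ga\<v\>^5\<v_*\>^5$.

(ii) This is Taylor's formula in $\sigma\in\mathbb S^2$. The first order term has mean zero in $\omega$.

(iii) The argument is a symmetrization of the kind used in \cite{HST}. For $\bar v_*\in[v_*,v_*']$ and any fixed $l'$,
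\begin{equation}\label{dir}
\E\iint r^\ga\<\bar v_*\>^{-K/2}\<v\>^{l'}(h'-h)^2dvdv_*\ls\theta^{2s'}\|\na_vh\|_{L^2}^{2s'}\|h\|_{L^2_K}^{2-2s'} .
\end{equation}
Indeed, by \eqref{cv} the left side is $\ls\theta^2\|\na_vh\|^2_{L^2}$ for $l'=-3$ and $\ls\|h\|_{L^2_K}^2$ for large $l'$, and we interpolate.

Let $Q^*\psi=\iint Bg_*(\psi'-\psi)d\sigma dv_*$ be the adjoint of $Q(g,\cdot)$. Integration by parts gives
\[
2\iint WQ(g,h)\pa h=-\iint(\pa W)hQ(g,h)-\iint WhQ(\pa g,h)-\iint\pa h\,\big\{Q^*(Wh)-WQ(g,h)\big\}.
\]
The first two terms are controlled by \eqref{dir} and the identity
\[
2\int WhQ(g,h)=-\int Bg_*W'(h'-h)^2+\int h^2\big\{WQ(g,1)+Q^*W\big\}.
\]
For the third term we write
\[
Q^*(Wh)-WQ(g,h)=\iint B(g_*W'-g_*'W)(h'-h)d\sigma dv_*+h\big\{Q^*W-WQ(g,1)\big\}.
\]
Here $|g_*W'-g_*'W|$ is at most $CA^2\theta\<v\>^{l+1}$ times an average of $\<\bar v_*\>^{-K/2}$ over the segment $[v_*,v_*']$. By Cauchy--Schwarz, \eqref{dir} and $\int\theta^{1+s'}d\beta\le C$, the $L^2_v$ norm of the whole expression is
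\[
\ls A^2\big(\|\na_vh\|_{L^2}^{s'}\|h\|_{L^2_K}^{1-s'}+\|h\|_{L^2_K}\big).
\]
Young's inequality concludes the proof.
\end{proof}

\subsection{Lower bounds}
The weak form of $Q$ and the symmetries of the collision give
\begin{align}
\int\phi\,Q(g,G\phi)&=\frac12\int Q(g,G)\phi^2-\frac12\int Bg_*G(\phi'-\phi)^2,\label{id1}\\
I_P(P)&=-\frac14\int BPP_*[\phi]^2+\frac14\iint\cC_{P,P}\,(\phi+\phi_*)^2.\label{id2}
\end{align}
The last term of \eqref{id2} vanishes if $P$ is a Maxwellian or if $\phi$ is a collision invariant. For $k\ge10$ let
\[
D_1=\int\mu\<v\>^{-3}(\phi^\perp)^2dv,\qquad D_2=\int\<v\>^{-2k-3}\phi^2dv .
\]
Let $\ga_0=\min(\ga,0)$. The classical coercivity estimate for cutoff kernels \cite{Guo,Mou} states that
\[
\int_{\theta\le\pi/2}r^{\ga_0}\mu\mu_*[\phi]^2\ge c\int\mu\<v\>^{\ga_0}(\phi^\perp)^2 .
\]
Since $[\phi]=[\phi^\perp]$, the part of the left side where $r<r_0$ or $\theta<r_0$ is at most half of the right side when $r_0$ is small. So there is a bounded kernel $B^\circ$, smaller than all the kernels \eqref{tr}, with
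\begin{equation}\label{gap}
\int B^\circ\mu\mu_*[\phi]^2\ge cD_1 .
\end{equation}
The next lemma is an $L^2$ Povzner inequality, close to the weighted coercivity estimates of \cite{CHJ}. Its first part needs no lower bound on $F$.

\begin{lem}\label{pov}
Let $m=\<v\>^{-2k}$ with $k\ge10$, and let $F\ge0$. There are $K,c,C$ such that
\[
I_F(m)\le\int m\phi^2\big(-c\,F*\Phi+C|F|_K\<v\>^{\ga-1}\big)dv\le C|F|_K\int m\phi^2dv .
\]
If moreover $|F-\mu|_K\le c$, then $I_F(m)\le-cD_2+C\int_{|v|\le C}\phi^2dv$.
\end{lem}
\begin{proof}
Put $U=\sqrt m\,\phi$ and $\beta_2=\int\sn^2d\beta$. We call $C|F|_K\int U^2\<v\>^{\ga-1}$ an error.

\step{Step 1: Estimate of $\int\phi\,Q(F,m\phi)$.} Since $v\cdot\omega=v_*\cdot\omega$, we have $\<v+\tn r\omega\>^2/\<v\>^2=1+\tn^2+Y$, where
\[
|Y|\ls\theta\<v_*\>^2\<v\>^{-1},\qquad|\E Y|\ls\theta^2\<v_*\>^2\<v\>^{-1},\qquad 1+\tn^2+Y\gtrsim\<v_*\>^{-2}.
\]
Taylor's formula at $1+\tn^2=\cs^{-2}$ yields
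\[
\frac{J\,\E m(v+\tn r\omega)}{m(v)}-1\le\cs^{2k-4}-1+C\theta^2\frac{\<v_*\>^C}{\<v\>},\qquad \cs^{2k-4}-1\le-\sn^2 .
\]
By \eqref{Qf} and \eqref{id1}, the term is at most $-\frac12\beta_2\int U^2F*\Phi$ plus an error.

\step{Step 2: Estimate of $\int\phi\,Q(m\phi,F)$.} We use \eqref{Qf}. Where $\tn r\le\<v\>/2$, the braces are $O(\theta^2\<r\>^2|F|_K\<v\>^{-K})$. Elsewhere the loss term $F(v)$ obeys the same bound. These parts are errors, by Schur's test and $k\ge10$.

In the original variables, the remaining gain term is at most
\[
\int d\beta\;\E\iint\Phi(r)F(v)\frac{\<v'\>^k}{\<v_*\>^k}|U_*||U'|\one_{\sn r\ge1/2}\,dv_*dv .
\]
From $\<v'\>\le\sn\<v_*\>+2\<v\>$ and $r\le2\<v\>\<v_*\>$, the quotient is at most $\sn^k(1+C\<v\>^{2k}/(\sn r))$. Apply Cauchy--Schwarz, then \eqref{cv} for the pair $(v,v')$, and $\Phi(r/\sn)\le\Phi(r)/\sn$. The part with $\sn^k$ is bounded by
\[
\int\sn^{k-2}d\beta\int U^2F*\Phi\le\frac{\beta_2}8\int U^2F*\Phi .
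\]
In the other part $\Phi(r)$ is replaced by $C\sn^{-1}\<v\>^{2k}\<r\>^{\ga-1}$, and the same computation gives an error. This proves the first claim.

If $F$ is close to $\mu$, then $F*\Phi\gtrsim\min(\<v\>^\ga,n_0)$. For large $|v|$ and $n_0$ this dominates both $C\<v\>^{\ga-1}$ and $\<v\>^{-3}$, which gives the second claim.
\end{proof}

\subsection{The inverse of the linearized operator}
Let $\cG$ be the space of smooth functions whose derivatives of all orders are $O(\mu^\lambda)$ for every $\lambda<1$. Let $\cG_0$ be its subspace with zero moments. By Lemma \ref{up}(ii), $Q(\cG,\cG)\subset\cG_0$. The next statement is of Grad--Caflisch type (see \cite{Caf,JLT} for cutoff kernels). It is proved in the Appendix.

\begin{lem}\label{inv}
For the kernel $B$, the operator $\cL_\mu:\cG_0\to\cG_0$ is bijective.
\end{lem}

\section{The implosion and its linear stability}
Let $V=\ep^{-a}$. The parameters are chosen in this order: $K$ large depending on $B$, then $N\ge10$ large, then $a$ small, then $\ep$ small, and finally $n=n'$ large. The exponent in $V^C$ may depend on $N$ but not on $a$, and only finitely many such exponents occur. So we may assume that $V^C\ep^c\to0$ for each of the fixed $c>0$ below. Constants and powers of $\log(1/\ep)$ are absorbed in $V^C$.

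\subsection{The approximate solution}
We consider
\begin{equation}\label{Be}
\pa_tF+v\cdot\na_xF=\ep^{-1}Q(F,F),\qquad t_0:=-\sqrt{V^2-1}\le t\le0 .
\end{equation}
Set $R=\sqrt{1+t^2}$, $\tau=\arctan t$, $y=x/R$ and $w=Rv-ty$. Then $dydw=dxdv$, $v=w\cos\tau+y\sin\tau$, and $\int_{\tau_0}^0R\,d\tau\ls\log V$. With $Q$ acting in $w$, equation \eqref{Be} becomes
\[
\cT F=\kappa Q(F,F),\qquad \cT=R^2(\pa_t+v\cdot\na_x)=\pa_\tau+w\cdot\na_y-y\cdot\na_w,\qquad\kappa=\ep^{-1}R^{-1-\ga}.
\]
Fix a smooth radial $\zeta$ with $\one_{|y|\le1}\le\zeta\le\one_{|y|\le2}$, and define
\[
\ell=2\zeta\log V,\quad T=e^\ell,\quad \na p=-\frac pTy,\quad p(0)=1,\quad\rho=\frac pT,\quad z=\frac w{\sqrt T},\quad M=\frac{\rho\,\mu(z)}{T^{3/2}} .
\]
From now on $\mu$, $\phi^0$, $D_1$ and $D_2$ refer to the variable $z$, and $k=10$. For $|y|\le V$, passing between $v$, $w$ and $z$ changes our norms by factors $V^C$. We have $p\sim1$ on $|y|\le6$, and $|\na\ell|\ls\log V$. A direct computation gives
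\begin{equation}\label{TM}
\cT M=(w\cdot\na\ell)\,EM,\qquad E=\tfrac12(|z|^2-5),
\end{equation}
which has zero moments. To a function $\phi$ we associate
\[
u=\sqrt T\int z\phi\mu\,dz,\qquad \pi=\frac p3\int|z|^2\phi\mu\,dz,\qquad\varsigma=\int E\phi\mu\,dz .
\]
These are the perturbations of velocity, pressure and entropy, and they determine $\phi^0$.

At $t=t_0$ we have $|v|\le|z|+2$ for $|y|\le2$. For $|y|\ge2$ we have $M\ls e^{-(|y|^2+|w|^2)/2}$ and $|v|^2\le|y|^2+|w|^2$. On $|y|\le1$ we have $\rho\sim V^{-2}$ and $v=(Vz+ty)/R$. Therefore
\begin{equation}\label{hot}
\iint M(t_0)e^{|v|^2/4}\le C,\qquad \iint_{|y|\le1,\ V\le|v|\le2V}M(t)|v|^2\ge c\quad\text{for }-1\le t\le0 .
\end{equation}
Fix a smooth $\chi$ with $\one_{[2,\infty)}\le\chi\le\one_{[1,\infty)}$.

\begin{lem}\label{hil}
There is a smooth function $F^a$, supported in $\{M\ge\ep^{N+3}\}$, with the following properties. Here $\pa^\alpha$ is any derivative in $(\tau,y,w)$ of order at most $20$.
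\begin{itemize}
\item[(i)] $0\le F^a\le2M$ and $|\pa^\alpha F^a|\le V^CM$. Also $F^a\ge M/2$ where $M\ge2\ep^{N+3}$.
\item[(ii)] $|\pa^\alpha(F^a-M)|\le V^C\ep\mu^{3/5}$ for $|y|\le6$, and $F^a=\chi(M/\ep^{N+3})M$ for $|y|\ge6$.
\item[(iii)] $\|\cT F^a-\kappa Q(F^a,F^a)\|_{H^{16}_{20}}\le\ep^{N+1}$, for the kernel $B$.
\end{itemize}
\end{lem}
\begin{proof}
Starting from $F_0=M$ we solve Hilbert's equations
\begin{equation}\label{He}
R^{1+\ga}\cT F_j=\cL_MF_{j+1}+\sum_{i=1}^jQ(F_i,F_{j+1-i}).
\end{equation}
Call a function admissible if it is invariant under simultaneous orthogonal transformations of $y$ and $w$, and is a finite sum $\sum a_i(\tau,y)g_i(z)$ of the following kind. The $g_i\in\cG$ are independent of $\ep$. The $a_i$ are supported in $|y|\le2+2(\tau-\tau_0)<6$, and each of their derivatives is $O(V^C)$. This class is preserved by $\cT$, by $Q$ and, on functions with zero moments, by $\cL_M^{-1}$ (Lemma \ref{inv}).

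Suppose that $\cT F_j$ is admissible with zero moments, as is true for $j=0$. Then \eqref{He} determines $F_{j+1}$ up to a term $M\phi^0$. The condition that $\cT F_{j+1}$ has zero moments is the linearized Euler system
\begin{gather*}
\rho\pa_\tau u+\na\pi+\rho y\Big(\frac{3\pi}{5p}-\frac25\varsigma\Big)=S_1,\qquad
\pa_\tau\pi+\frac53p\operatorname{div}u-\rho y\cdot u=S_2,\\
\pa_\tau\varsigma+u\cdot\Big(\frac52\na\ell+\frac yT\Big)=S_3,
\end{gather*}
whose sources have the properties of the $a_i$. We solve it with zero data. The solution is radial. It has the required support because the sound speed in $|y|\ge2$ is $\sqrt{5/3}<2$.

The energy $\int\rho|u|^2+\frac35\pi^2/p+\rho\varsigma^2$ grows at a rate at most $C\log V$, apart from the sources. The coefficients do not depend on $\tau$, so all $\tau$-derivatives of the solution are $O(V^C)$ in $L^2$. If they are $O(V^C)$ in $H^l$, the first two equations bound $\na\pi$ and $\operatorname{div}u$ in $H^l$, together with their $\tau$-derivatives. Since $\operatorname{curl}u=0$, this bounds $\pi$ and $u$ in $H^{l+1}$. The third equation then bounds $\varsigma$. Thus $F_{j+1}$ is admissible.

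Let $F^a=\chi(M/\ep^{N+3})\sum_{j\le N+2}\ep^jF_j$. Choose $\lambda<1$ with $(1-\lambda)(N+3)\le\frac12$. On the support of $F^a$ we have $|y|+|z|\le V$, and $\ep|\pa^\alpha F_j|\le V^C\ep\mu^\lambda\le V^C\ep^{1/2}M$ for $j\ge1$. This gives (i) and (ii). The sum without the cutoff has residual $O(V^C\ep^{N+2})$. The cutoff changes the sum by $O(V^C\ep^{N+5/2})$ in the norms used, and Lemma \ref{up}(i) gives (iii).
\end{proof}

\subsection{The energy estimate}
Let $\T_\Lambda=(\R/\Lambda\mathbb Z)^3$ with $\Lambda\ge\ep^{-1/2}$. The support of $F^a$ fits in one period. Define the radius $\varrho$ by $\rho=\ep^4$ on $|y|=\varrho$, so that $\varrho\ls\sqrt{\log(1/\ep)}\ll\log V$.

In the rest of this section the kernel is \eqref{tr} with $n=n'<\infty$, and $F\ge0$ is a given function on $[t_0,t_1]\times\T_\Lambda\times\R^3$ with
\begin{equation}\label{hyp}
|F-F^a|_K\le\ep^{10}\ \text{ for }|y|\le\varrho,\qquad |F-F^a|_K\le\ep^{5/4}\ \text{ everywhere}.
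\end{equation}
Let $\alpha(y)$ be smooth, equal to $0$ for $|y|\le\varrho$ and to a right angle for $|y|\ge2\varrho$, with $|\na\alpha|\ls1/\varrho$. With $w_1=R(|v|^2+\varrho^2)^{1/2}$, define
\begin{gather*}
m=\big(T+|w|^2\cos^2\alpha+w_1^2\sin^2\alpha\big)^{-10},\qquad P=\chi(M/\ep^3)(F^a-\ep^4),\\
G=P+\ep^{3/2}Tm,\qquad W=T/G .
\end{gather*}
For $|y|\ge2\varrho$ the weight $m$ does not depend on $x$, so it is defined on $\T_\Lambda$. At each $(t,x)$ it is a multiple of $\<\cdot\>^{-20}$, after a translation and a dilation of size $V^{\pm C}$. We have $\cT w_1=tw_1$, and $\big||w|-w_1\big|\le3R\varrho\le3w_1$ for $|y|\le2\varrho$. It follows that
\begin{equation}\label{Tm}
|\cT m|\le\big(C(R+\varrho)+V^C\one_{|y|\le2}\<z\>^{-1}\big)m .
\end{equation}
The function $P$ vanishes for $|y|\ge\varrho$. For $|y|\le\varrho$, Lemma \ref{hil} and \eqref{hyp} give
\begin{equation}\label{P1}
0\le P\le F,\qquad|F-P|_K\le V^C\ep^3,\qquad P\ge M/4\ \text{ where }M\ge2\ep^3,\qquad M\le4G .
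\end{equation}
For the last inequality, note that $M\le V^C\ep^2m$ where $M\le2\ep^3$. Moreover, for derivatives $\pa^j$ of order $j\le2$,
\begin{equation}\label{P2}
|\pa^j(P-M)|\le V^C\ep\mu^{3/5}\ \ (|y|\le6),\qquad |P-M|_K\le V^C\ep^3,\ \ \cT P=0\ \ (6\le|y|\le\varrho).
\end{equation}
Finally $V^{-C}\<v\>^{20}\le W\le V^C\ep^{-3/2}\<v\>^{20}$, and the derivatives of $W$ up to order four are bounded by $V^C\ep^{-15/2}\<v\>^{20}$.

For $h=G\phi$ we define
\[
\fe=\int TG\phi^2dw,\quad\cE=\frac12\int\fe\,dy,\quad\cN=\fe+\ep^{-1}D_1+\ep^{1/2}D_2,\quad\cD=\int_{|y|\le6}\cN dy .
\]
For $|y|\le\varrho$ we have $p\int\mu\phi^2dz\le4\fe$ and $D_2\le V^C\ep^{-3/2}\fe$. For $|y|\le6$,
\begin{equation}\label{mic}
\int\mu^{1/2}(\phi^\perp)^2dz\le V^C\ep^{1/6}\cN,\qquad\|h-M\phi^0\|_{L^2_8}^2\le V^C\ep\,\cN .
\end{equation}
The first bound follows from $\mu^{1/2}\ls\ep^{-5/6}\mu\<z\>^{-3}+\ep^{2/3}\<z\>^{-23}$, which is seen by comparing $\mu$ with $\ep^{3/2}$. The second follows from $h-M\phi^0=M\phi^\perp+(G-M)\phi$ and $|G-M|\le V^C\ep\<z\>^{-20}$.

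\begin{lem}\label{en}
If $h$ is smooth, decays rapidly in $v$ and solves $\cT h=\kappa\cL_Fh+S$, then
\[
\frac{d\cE}{d\tau}+V^{-C}\cD\le C(R+\log V)\cE-\int p\,\varsigma\,u\cdot\na\ell\,dy+\iint T\phi S .
\]
\end{lem}
\begin{proof}
Since $I_F$ is linear, $d\cE/d\tau-\iint T\phi S$ is the integral in $y$ of
\[
\kappa\ep^{3/2}T^2I_F(m)+\kappa TI_F(P)+\frac12\int\phi^2\big(Pw\cdot\na T-T\cT P-\ep^{3/2}T^2\cT m\big)dw .
\]
Call a term negligible if it is at most $V^C\ep^c(\fe+\one_{|y|\le6}\cN)$. By \eqref{mic} we have the following rule on $|y|\le6$:
\begin{equation}\label{rule}
\begin{gathered}
\text{if a quadratic form satisfies }|\mathfrak q(\phi)|\le V^C\textstyle\int\mu^{1/2}\phi^2dz,\\
\text{then }\mathfrak q(\phi)-\mathfrak q(\phi^0)\text{ is negligible.}
\end{gathered}
\end{equation}

\step{Step 1: Estimate of $I_F(m)$.} For $|y|\ge\varrho$ we have $\kappa|F|_K\le V^C\ep^{1/4}$. The term is negligible by the first part of Lemma \ref{pov}. For $|y|\le\varrho$, the function $T^{3/2}F/\rho$ is within $V^C\ep$ of $\mu$. The second part of Lemma \ref{pov} gives
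\[
\kappa\ep^{3/2}T^2I_F(m)\le-V^{-C}\ep^{1/2}\rho D_2+V^C\ep^{1/2}\fe .
\]

\step{Step 2: Estimate of $I_F(P)$.} Write $I_F(P)=I_{F-P}(P)+I_P(P)$. Since $F-P\ge0$, we obtain from \eqref{id1}, Lemma \ref{up} and \eqref{P1} that
\[
\kappa I_{F-P}(P)\le\frac\kappa2\int Q(F-P,P)\phi^2+\kappa\int\phi\,Q(P\phi,F-P)\le V^C\ep^2D_2 .
\]
This is negligible. For $I_P(P)$ we use \eqref{id2}, $\cC_{M,M}=0$, Lemma \ref{up}(ii) and \eqref{P2}. If $|y|\ge6$, the term with $\kappa\cC_{P,P}$ is again at most $V^C\ep^2D_2$. If $|y|\le6$, it is negligible by \eqref{rule}, because it vanishes at $\phi^0$.

Still for $|y|\le6$, we have $PP_*\ge MM_*/16$ on the set $\{\mu\mu_*\ge\ep^2\}$, which is invariant under collisions. Its complement contributes at most $C\ep^{7/4}D_2$ to \eqref{gap}. Hence
\[
\kappa\int BPP_*[\phi]^2\ge V^{-C}\ep^{-1}D_1-V^C\ep^{3/4}D_2,
\]
and the last term is negligible.

\step{Step 3: Estimate of the transport terms.} By \eqref{Tm} and H\"older's inequality, the term with $\cT m$ is at most
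\[
C(R+\varrho)\fe+V^C\one_{|y|\le2}\,\fe^{2/3}(\ep^{3/2}D_2)^{1/3},
\]
and the second part is negligible. The terms with $P$ vanish for $|y|\ge6$. For $|y|\le6$ we may replace $P$ by $M$ and $\phi$ by $\phi^0$, by \eqref{P2} and \eqref{rule}. By \eqref{TM}, what remains is
\[
\frac p2\sqrt T\,\na\ell\cdot\int z(1-E)(\phi^0)^2\mu\,dz=-p\,\varsigma\,u\cdot\na\ell .
\]
The equality uses $\int z_1^2|z|^2\mu=5$ and $\int z_1^2|z|^4\mu=35$. The negligible terms are absorbed by $\cE$ and by the dissipation found in Steps 1 and 2.
\end{proof}

\subsection{Cancellation of the entropy coupling}
The term $p\varsigma u\cdot\na\ell$ can be as large as $(V\log V)\fe$. We now remove it.

\begin{prop}\label{lin}
Assume \eqref{hyp}, and let $h$ be as in Lemma \ref{en}. Then
\[
\sup_{[t_0,t_1]}\|h\|_{L^2_{10}}^2\le\ep^{-20}\Big(\|h(t_0)\|_{L^2_{10}}^2+\int_{\tau_0}^{\tau_1}\Big(\Big|\iint WhS\Big|+\|S\|_*^2\Big)d\tau\Big).
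\]
\end{prop}
\begin{proof}
\step{Step 1: Entropy waves.} By Lemma \ref{inv} there is an isotropic vector field $\mathbf b\in\cG^3$ with $\cL_\mu\mathbf b=zE\mu$. Adding a multiple of $z\mu$, we arrange that $\int|z|^2z\otimes\mathbf b=0$. Then $\int z\otimes\mathbf b=d_0\,\mathrm{Id}$, and $d_0>0$ because
\[
-\tfrac{15}2d_0=\int\mathbf b\cdot zE=\int\mathbf b\cdot\cL_\mu\mathbf b/\mu<0 .
\]
Since $\int E\mu=-1$ and $\int|z|^2E\mu=0$, the functions $z_i\mathbf b_j+d_0\delta_{ij}E\mu$ have zero moments. So does $\cT(EM)+(y\cdot w)M/T$.

Let $\nu=\kappa\rho T^{\ga/2}$ and $d=d_0T/\nu$. For $\eta(\tau,y)$ supported in $|y|\le3$, put
\[
h_\eta=\eta EM+\rho T^{-1}\nu^{-1}\na\eta\cdot\mathbf b(z).
\]
For the kernel $B$ we have $\kappa\cL_Mh_\eta=(w\cdot\na\eta)EM$. Consequently
\begin{equation}\label{wave}
(\cT-\kappa\cL_F)h_\eta=(\pa_\tau\eta-d\Delta\eta)EM-\eta\,\frac{y\cdot w}TM+\Sigma_1+\Sigma_2,
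\end{equation}
where $\Sigma_1$ has zero moments and
\[
|\Sigma_1|\le V^C\big(|\eta|+\ep|\na\eta|+\ep|\na^2\eta|\big)\mu^{1/2},\qquad
|\Sigma_2|\le V^C\ep\big(|\eta|+|\na\eta|+|\na\pa_\tau\eta|\big)\<z\>^{-20}.
\]
Here $\kappa\cL_{F^a-M}h_\eta$ has been put in $\Sigma_1$, by Lemma \ref{up}(ii). The term $\kappa\cL_{F-F^a}h_\eta$ and the error made by truncating the kernel have been put in $\Sigma_2$.

\step{Step 2: Choice of $\eta$.} Let $q=\rho^{-1}\na\ell\cdot\int wh\,dw$, which is supported in $|y|\le2$. Modify $d$ for $|y|\ge4$ so that $d\ge V^{-C}\ep$ and $d+|\na d|\le V^C\ep$ on $\R^3$. Solve
\[
\pa_\tau\psi=\operatorname{div}(d\na\psi)+q,\qquad\psi(\tau_0)=0 .
\]
Let $\Xi=\ep^{-0.51}$, and let $\Pi$ be the Fourier multiplier with symbol $\zeta(\xi/\Xi)$. Fix a smooth $\zeta_1$ with $\one_{|y|\le2}\le\zeta_1\le\one_{|y|\le3}$, and set
\[
\eta=\zeta_1\Pi\psi,\qquad\tilde h=h+h_\eta .
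\]
From now on $\phi,u,\varsigma,\cE,\cN,\cD$ refer to $\tilde h$. We put $\cY=\sup\cE+\int\cD\,d\tau$, and $\|\cdot\|$ is the norm of $L^2_y$.

Since $\int wEM\,dw=0$, we have $\|q\|\le V^C(\cE^{1/2}+\ep\Xi\|\psi\|)$. By \eqref{mic} we also have
\begin{equation}\label{q}
\|q-u\cdot\na\ell\|\le V^C\big(\ep^{1/2}\cD^{1/2}+\ep\Xi\|\psi\|\big).
\end{equation}
The energy estimate for $\psi$ now gives
\begin{equation}\label{psi}
\sup\big(\|\psi\|^2+\|q\|^2+\|h\|^2_{L^2_{10}}\big)+\ep\int\|\na\eta\|^2d\tau\le V^C\cY .
\end{equation}
We write $\Pi\operatorname{div}(d\na\psi)=\Delta\Pi(d\psi)-\operatorname{div}\Pi(\psi\na d)$. The commutator of $\Delta\Pi$ with $d$ has norm $\ls\Xi\|\na d\|_\infty$. Therefore
\begin{equation}\label{eta}
\|\pa_\tau\eta-d\Delta\eta-q\|\le\|(1-\Pi)q\|+V^C\ep\Xi\,\cY^{1/2}.
\end{equation}
Bernstein's inequality also gives
\begin{equation}\label{eta2}
\ep\|\na^2\eta\|\le V^C\ep^{-0.02}\cY^{1/2},\qquad\ep\|\na\eta\|+\ep\|\na\pa_\tau\eta\|\le V^C\ep^{0.47}\cY^{1/2}.
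\end{equation}

\step{Step 3: Estimate of $(1-\Pi)q$.} This is a velocity averaging argument, see \cite{GLPS}. We have
\[
\cL_Fh=\cL_F(\tilde h-M\phi^0)+\cL_{F-M}(M\phi^0)-\cL_Fh_\eta .
\]
By Lemma \ref{up}(i) and \eqref{mic}, for $|y|\le3$,
\[
\|\kappa\cL_Fh\|_*\le V^C\big(\ep^{-1/2}\cN^{1/2}+|\eta|+|\na\eta|\big).
\]
In view of \eqref{psi}, the function $g=\zeta_1h$ satisfies
\[
(\pa_\tau+w\cdot\na_y)g=\Sigma,\qquad\int\|\Sigma\|_*^2d\tau\le V^C\Big(\ep^{-1}\cY+\int\|S\|_*^2d\tau\Big).
\]
Let $A=\ep^{-1/1000}$, and take the Fourier transform in $y$. For $|\xi|\ge\Xi$, $0<\tau'<A/|\xi|$ and $\tau\ge\tau_0+A/\Xi$,
\[
\int w\hat g(\tau)dw=\int we^{-i\tau'\xi\cdot w}\hat g(\tau-\tau')dw+\int_0^{\tau'}\!\!\int we^{-i\tau''\xi\cdot w}\hat\Sigma(\tau-\tau'')dw\,d\tau'' .
\]
We square this identity, average it in $\tau'$ and integrate it in $\tau$. By Plancherel's theorem in the direction of $\xi$, the first term contributes at most $CA^{-1}\int\|\hat g\|_{L^2_3}^2d\tau$. In the second term the test function, divided by $\<w\>^3$, has $H^4$ norm $\ls A^4$. So this term contributes at most $CA^{10}\Xi^{-2}\int\|\hat\Sigma\|_*^2d\tau$.

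The initial interval of length $A/\Xi$ is controlled by \eqref{psi}. The commutator of $\Pi$ with $\rho^{-1}\na\ell$ has norm at most $V^C/\Xi$. Since $A^{10}\Xi^{-2}\ep^{-1}=\ep^{0.01}$, we obtain
\begin{equation}\label{av}
\int\|(1-\Pi)q\|^2d\tau\le V^C\ep^{1/1000}\cY+\int\|S\|_*^2d\tau .
\end{equation}

\step{Step 4: Conclusion.} Call a function of $\tau$ a remainder if the integral of its modulus is at most $V^C\ep^c\cY+\ep^{-18}\int\|S\|_*^2d\tau$. We apply Lemma \ref{en} to $\tilde h$. Its source is $S$ plus the right side of \eqref{wave}, and each part is paired with $T\phi$.
\begin{itemize}
\item The first term of \eqref{wave} gives $\int p\varsigma(\pa_\tau\eta-d\Delta\eta)dy$. By \eqref{q}, \eqref{eta} and \eqref{av}, this is $\int p\varsigma u\cdot\na\ell\,dy$ plus a remainder. It cancels the coupling in Lemma \ref{en}.
\item The second term gives $-\int\rho\eta\,y\cdot u\le C(\cE+\int\rho\eta^2)$, because $\rho|u|^2\le4\fe$.
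\item $\Sigma_1$ is paired with $\phi^\perp$ only. By \eqref{mic} and \eqref{eta2} it gives a remainder, since $\frac1{12}>0.02$.
\item $\Sigma_2$ gives a remainder, by \eqref{eta2} and $D_2^{1/2}\le\ep^{-1/4}\cN^{1/2}$.
\item $S$ gives $\iint WhS+\iint Wh_\eta S$. The last integral is at most $\ep^{-8}\cY^{1/2}\|S\|_*$, a remainder.
\end{itemize}
Next, $\int\rho d\,\eta\Delta\eta\le V^C\ep\|\eta\|\|\na\eta\|$. So \eqref{q}, \eqref{eta} and \eqref{av} show that, up to a remainder,
\[
\frac d{d\tau}\int\rho\eta^2\le2\int\rho\eta\,u\cdot\na\ell\le C\log V\Big(\cE+\int\rho\eta^2\Big).
\]
Thus $\cE+\int\rho\eta^2$ grows at a rate at most $C(R+\log V)$, and the exponential of the integral of this rate is $V^C$. Since $\eta(\tau_0)=0$, Gronwall's lemma gives
\[
\cY\le V^C\Big(\ep^{-3/2}\|h(t_0)\|^2_{L^2_{10}}+\ep^c\cY+\int\Big|\iint WhS\Big|d\tau+\ep^{-18}\int\|S\|_*^2d\tau\Big).
\]
We absorb the term with $\cY$ and use \eqref{psi}.
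\end{proof}

\section{Nonlinear stability and loss of moments}

\subsection{An implosion inside a given gas}
\begin{prop}\label{imp}
There are $a,c,C>0$, depending only on $B$, with the following property. Let $0\le g\in C_c^\infty(\T^3\times\R^3)$ vanish near $x=0$, and let $A\ge1$. For small $\ep$ and $\ep^{-1/2}\le\Lambda\le\ep^{-A}$, put
\[
V=\ep^{-a},\qquad\fm=\frac1{\ep\Lambda^2},\qquad t_*=\frac{|t_0|}\Lambda,\qquad F^\sharp(x,v)=\frac\Lambda\ep F^a(t_0,\Lambda x,v).
\]
Then \eqref{B} has a smooth solution $\mathsf F$ on $[0,t_*]$ with datum $g+F^\sharp$. Moreover
\begin{gather}
\iint F^\sharp\big(e^{|v|^2/4}+\log(1+F^\sharp)\big)\le CA\,\fm\log\frac1\ep,\label{cost}\\
\iint_{V\le|v|\le2V}\mathsf F(t)|v|^2\ge c\,\fm\qquad\text{for }t_*-\Lambda^{-1}\le t\le t_* .\label{gain}
\end{gather}
\end{prop}
\begin{proof}
If $F$ solves \eqref{Be} on $\T_\Lambda$, then $\mathsf F=\ep^{-1}\Lambda F(t_0+\Lambda t,\Lambda x,v)$ solves \eqref{B}. This scaling multiplies integrals in $(x,v)$ by $\fm$. So \eqref{cost} follows from \eqref{hot} and $F^a\le2M\le1$. Below, $C_*$ denotes constants that do not depend on $N$ or $A$.

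\step{Step 1: The background.} Let $g_0=g$ and
\[
(j+1)g_{j+1}=-v\cdot\na_xg_j+\sum_{i\le j}Q(g_i,g_{j-i}),
\]
with the kernel $B$. These are $C_c^\infty$ functions which vanish on a common neighborhood of $x=0$. Put
\[
\bar F=F^a+F^b,\qquad F^b=\frac\ep\Lambda\sum_{j\le3N}\Big(\frac{t-t_0}\Lambda\Big)^jg_j\Big(\frac x\Lambda,v\Big).
\]
Then $|F^b|_K\ls\ep^{3/2}$, and $F^b$ vanishes for $|y|\le V$. In particular it does not interact with $F^a$. For large $n$, the residual $\mathcal R=\cT\bar F-\kappa Q(\bar F,\bar F)$ for the kernel \eqref{tr} satisfies $\|\mathcal R\|_{H^{16}_{20}}\le\ep^N$.

This kernel is bounded and $\theta$ is bounded below on its support. By \eqref{cv},
\[
\|Q(g,h)\|_{L^\infty_l}\le C_{n,l}\big(\|g\|_{L^\infty_l}\|h\|_{L^\infty_4}+\|g\|_{L^\infty_4}\|h\|_{L^\infty_l}\big).
\]
So the usual iteration gives a smooth solution $F\ge0$ with $F(t_0)=\bar F(t_0)\ge0$. It continues as long as it is bounded in $L^\infty_4$. Let $f=F-\bar F$, and let $[t_0,t_1]$ be an interval on which
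\begin{equation}\label{boot}
\|f\|_{H^{16}}\le\ep^{N/2},\qquad\|f\|_{L^\infty_7}\le1 .
\end{equation}

\step{Step 2: Estimate of the weights.} We have $\<v'\>^2=\cs^2\<v\>^2+\sn^2\<v_*\>^2+Y$, where $\E Y=0$ and $|Y|\le\theta|v||v_*|$. For $j\ge4$, Taylor's formula and convexity give Povzner's inequality
\[
\E[\<\cdot\>^j]\le C_j\theta^2\big(\<v\>^{j-2}\<v_*\>^2+\<v\>^2\<v_*\>^{j-2}\big).
\]
Since $\ga\le1$,
\[
\frac d{dt}\|F\|_{L^1_j}\le\frac{C_j}\ep\|F\|_{L^\infty_7}\|F\|_{L^1_{j-1}}\le\frac{C_jV^C}\ep\|F\|_{L^1}^{1/j}\|F\|_{L^1_j}^{1-1/j}.
\]
The initial moments are $O(1+\ep\Lambda^2)$. Hence $\|f\|_{L^1_j}\le C_j\ep^{-2j-2A}$. Split at $\<v\>=\ep^{-3}$, use $|f|\le1$, and take $j$ large. For each fixed $l$ this gives
\begin{equation}\label{wt}
\|f\|_{L^2_l}\le\ep^{-3l}\|f\|_{L^2}+\ep^N .
\end{equation}
We also use the standard interpolation inequality
\begin{equation}\label{int}
\|f\|_{H^{j-1}_l}\le\delta\|f\|_{H^j}+C\delta^{-C}\|f\|_{L^2_{jl}},\qquad0<\delta<1 .
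\end{equation}
Let $Z$ stand for the six fields $\na_x$ and $t\na_x+\na_v$. They commute with $\cT$ and obey the Leibniz rule for $Q$. By \eqref{boot}--\eqref{int} and Sobolev's inequality,
\begin{equation}\label{sm}
|Z^\beta f|_K\le\ep^{N/2-C_*}\qquad\text{for }|\beta|\le8 .
\end{equation}
For large $N$ this implies \eqref{hyp} and improves the second bound in \eqref{boot}.

\step{Step 3: Estimate of $f$.} Let $X_j=\sup_{[t_0,t_1]}\|f\|_{H^j}$. We have $f(t_0)=0$ and
\[
\cT f=\kappa\cL_Ff-\kappa Q(f,f)-\mathcal R .
\]
Proposition \ref{lin}, Lemma \ref{up}(i), \eqref{wt} and \eqref{sm} give $X_0\le\ep^{-C_*}(\ep^N+\ep^{N/2}X_0)$. Thus $X_0\le\ep^{N-C_*}$.

For $|\alpha|=16$ we have $\cT Z^\alpha f=\kappa\cL_FZ^\alpha f+S_\alpha$. Here $S_\alpha+Z^\alpha\mathcal R$ is a linear combination of
\[
\kappa Q(Z^\beta\mathsf g,Z^{\alpha-\beta}f)\quad\text{and}\quad\kappa Q(Z^{\alpha-\beta}f,Z^\beta\mathsf g),\qquad\beta\ne0,
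\]
where either $\mathsf g=\bar F$, or $\mathsf g=f$ and $|\beta|\le8$. To bound $\iint WZ^\alpha f\,S_\alpha$, we apply Lemma \ref{up}(iii) to the terms of the first kind with $|\beta|=1$. For all other terms, and for $\|S_\alpha\|_*$, we use Lemma \ref{up}(i). With \eqref{int} and \eqref{wt}, Proposition \ref{lin} then gives, for all $0<\delta<1$,
\[
X_{16}^2\le\ep^{-C_*}\big(\delta X_{16}^2+\delta^{-C_*}(X_0^2+\ep^{2N})\big).
\]
Choosing $\delta=\frac12\ep^{C_*}$, we get $X_{16}\le\ep^{N-C_*}$ with a new $C_*$. We now fix $N$ so large that this improves \eqref{boot}. By continuity, $F$ exists and satisfies \eqref{boot} on $[t_0,0]$.

\step{Step 4: Removal of the truncation.} Fix $\ep$. Step 2 bounds all moments uniformly in $n$. Let $j>16$, and suppose that $f$ is bounded in $H^{j-1}$ uniformly in $n$. Then so is $|Z^\beta f|_K$ for $|\beta|\le j/2$. The argument for $X_{16}$ then bounds $X_j$, and it needs no further smallness. A subsequence therefore converges, as $n\to\infty$, to a smooth solution for the kernel $B$ which satisfies \eqref{boot}. Finally \eqref{gain} follows from \eqref{hot}, Lemma \ref{hil}(i) and \eqref{boot}.
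\end{proof}

\subsection{Proof of Theorem \ref{T1}}
By density and a diagonal argument, we may assume that $F_0=g$ is as in Proposition \ref{imp}. Fix a small $\delta>0$, take $A=1$, and choose $\Lambda$ so that $\fm=\delta/\log V$. The right side of \eqref{cost} is $C\delta/a$. Hence $\|F^\sharp\|_X\to0$ as $\delta\to0$, uniformly in $\ep$. By \eqref{gain}, for $t_*-\Lambda^{-1}\le t\le t_*$,
\begin{equation}\label{fin}
\iint_{|v|\le2V}\mathsf F(t)\,\Omega(|v|)\ge c\,\delta\inf_{r\ge V}\frac{\Omega(r)}{r^2\log r}.
\end{equation}
As $\ep\to0$, the right side tends to infinity and $t_*\le V\ep^{1/2}\to0$. Let $\ep\to0$ first and then $\delta\to0$. \qed

\begin{rmk}\label{Sob}
Let $0\le r<1/2$, and take $\Lambda=\ep^{-A}$ with $A(\frac12-r)>2$. Then $\|F^\sharp\|_{H^r_xL^2_l}\le V^C\ep^{-1}\Lambda^{r-1/2}\to0$ for every $l$. At the same time $m_k(t_*)\ge c\ep^{2A-1}V^{k-2}\to\infty$ for $k>2+2A/a$. The function $g$ can be chosen arbitrarily close to $\mu$ in $H^r_xL^2_l$.
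\end{rmk}

\subsection{Proof of Theorem \ref{T2}}
We need a weak--strong stability estimate. For cutoff kernels, results of this kind go back to Lions \cite{Lio}; see also \cite{HJK}. The use of the energy inequality to reduce to one sign of the difference is due to Lu \cite{Lu}. The Appendix gives a proof that is uniform in the cutoff.

\begin{lem}\label{ws}
Assume {\bf(A1)}--{\bf(A3)}, and let $\mathsf F$ be a smooth solution on $[0,t_*]$. There is $C_{\mathsf F}$ such that every weak solution satisfies
\[
\|F(t)-\mathsf F(t)\|_{L^1_2}\le C_{\mathsf F}\|F(0)-\mathsf F(0)\|_{L^1_2}\qquad\text{for a.e. }t\le t_* .
\]
\end{lem}

Let $k_1=3+1/a$. Let $\mathcal O_i$ be the interior of the set of data in $X$ for which every weak solution satisfies
\[
\operatorname*{ess\,sup}_{t<1/i}\iint F\,\Omega>i\qquad\text{and}\qquad\int_0^{1/i}m_{k_1}\,dt>i .
\]
Consider the solution $\mathsf F$ from the proof of Theorem \ref{T1}. By \eqref{gain} and $\Lambda\le1/\ep$,
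\[
\int_0^{t_*}\iint_{|v|\le2V}\mathsf F\<v\>^{k_1}\ge c\,\fm\,\ep V^{k_1-2}=\frac{c\,\delta V}{\log V}.
\]
For small $\ep$, this quantity and \eqref{fin} both exceed $i+1$, and $t_*<1/i$. Both involve only $|v|\le2V$. By Lemma \ref{ws}, a whole neighborhood of $\mathsf F(0)$ in $X$ then has the required property, so $\mathsf F(0)\in\mathcal O_i$. Thus each $\mathcal O_i$ is open and dense. By Baire's theorem, $\bigcap_i\mathcal O_i$ is a dense $G_\delta$ set, and it has the stated property. \qed

\section{Appendix: proofs of Lemmas \ref{inv} and \ref{ws}}

\subsection{Proof of Lemma \ref{inv}}
Injectivity follows from \eqref{id2} and \eqref{gap}. Let $g\in\cG_0$.

\step{Step 1: A Schwartz solution.} Let $k\ge10$, $G=\mu+\delta\<v\>^{-2k}$ and $h=G\phi$. By \eqref{id2}, \eqref{gap} and Lemma \ref{pov},
\[
-I_\mu(G)\ge cD_1+c\delta D_2-C\delta\big(D_1+\|\phi^0\|_{L^2(\mu)}^2\big).
\]
If $\bar h$ is the vector of moments of $h$, then $\|\phi^0\|_{L^2(\mu)}\ls|\bar h|+\delta D_2^{1/2}$. For small $\delta$ we conclude that, for all $\lambda\ge0$,
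\begin{equation}\label{co}
\|h\|_{L^2_{k-3/2}}^2+\lambda\|h\|^2_{L^2_k}\le C\int\frac hG(\lambda-\cL_\mu)h+C|\bar h|^2 .
\end{equation}

Take $k=10$, $n=n'<\infty$ and $\lambda=1/n$. The operator $\cL_\mu$ is then bounded, symmetric and nonpositive on $L^2(1/\mu)$, and it is bounded on $L^2_{10}$. So $(\cL_\mu-\lambda)h=g$ has a solution with zero moments. By \eqref{gap}, $\int h^2\<v\>^{-3}/\mu$ is bounded uniformly in $n$. Applying \eqref{co} to difference quotients shows that $h\in H^j_{10}$ for all $j$.

Now apply \eqref{co} to $\pa^\alpha h$ with $|\alpha|=j$. The terms in which derivatives fall on $\mu$ are treated with Lemma \ref{up} and \eqref{int}, exactly as in Step 3 of Proposition \ref{imp}, with $W=1/G$. This bounds $\|h\|_{H^j}$ uniformly in $n$. In the limit we obtain a Schwartz solution of $\cL_\mu h=g$ with zero moments. Interpolation on unit balls with the Gaussian $L^2$ bound gives $|h|\ls\mu^{2/5}$.

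\step{Step 2: Barriers.} We claim that for $0<\lambda<1$,
\begin{equation}\label{bar}
\cL_\mu\mu^\lambda\le-c\<v\>^\ga\mu^\lambda\qquad\text{for large }|v|.
\end{equation}
With $\psi=\mu^{\lambda-1}$ we have $\cL_\mu\mu^\lambda=\mu\iint B\mu_*[\psi]d\sigma dv_*$. We split the integral at a small angle $\theta_0$.

Concavity gives $\mu_*(\psi'-\psi)\le(1-\lambda)\psi(\mu_*'-\mu_*)$. By \eqref{Qf} with $h=1$, the integral of this over $\theta\le\theta_0$ is at most $C\theta_0^{2-2s}\<v\>^\ga\psi$. On the segment $[v_*,v_*']$ we have $|\bar v_*|^2\le(1+C\theta_0)|v_*|^2+C\theta_0|v|^2$. So by Taylor's formula the integral of $\mu_*(\psi_*'-\psi_*)$ over $\theta\le\theta_0$ is $O(\psi^{1/2})$.

For $\theta>\theta_0$, the quotient $(\psi'+\psi_*')/\psi$ is bounded by $C\psi_*$, and it tends to zero as $|v|\to\infty$ for fixed $v_*$. By dominated convergence the gain term is $o(\<v\>^\ga\psi)$. The loss term is at most $-c\<v\>^\ga\psi$, with $c$ independent of $\theta_0$. This proves \eqref{bar}.

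\step{Step 3: Gaussian decay.} Jensen's inequality gives $\E\mu(v+\tn r\omega)\ge\mu(v)(1-\tn^2r^2/2)$. Let
\[
\mathcal Af=\cL_\mu f+C\mu\int r^{\ga+2}f_*\,dv_* .
\]
By \eqref{Qf}, for large $C$ we have $\mathcal Af(v)\ge0$ whenever $f\ge0$ and $f(v)=0$. The operator $\mathcal A$ also satisfies \eqref{bar}, and $\mathcal Ah=o(\<v\>^\ga\mu^\lambda)$.

Take $A$ large, and let $\delta\ge0$ be the least number with $h\le A\mu^\lambda+\delta\mu^{1/3}$. If $\delta>0$, there is a contact point, since $|h|\ls\mu^{2/5}$. It lies outside any given ball when $A$ is large. At that point
\[
0\le\mathcal A(A\mu^\lambda+\delta\mu^{1/3}-h)<0,
\]
which is impossible. The same argument applies to $-h$. So $|h|\ls\mu^\lambda$ for all $\lambda<1$, and interpolation gives the same for the derivatives. \qed

\subsection{Proof of Lemma \ref{ws}}
We prove the estimate for the kernels $B\one_{\theta\ge1/n}$, with a constant independent of $n$. For these kernels $\mathsf F$ has a residual which tends to zero in $L^1_2$, and we omit it from the notation. The estimate passes to weak limits by convexity. If $b$ is integrable we take $n=\infty$.

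Let
\[
f_-=(\mathsf F-F)_+\le\mathsf F,\qquad f_+=(F-\mathsf F)_+,\qquad h=\min(F,\mathsf F),\qquad\varphi=\<v\>^2,\qquad\psi=\varphi\one_{f_->0}.
\]
A renormalized solution solves the equation along almost every characteristic \cite{DL}. Where $f_->0$ we have $F=h$ and $Q(F,F)\ge Q(F,h)$. Therefore
\[
(\pa_t+v\cdot\na_x)f_-\le\one_{f_->0}\big\{Q(h,f_-)+Q(f_-,\mathsf F)-Q(f_+,h)\big\}.
\]
Where $f_-=0$ we have $Q(h,f_-)\ge0$. Since $\varphi$ is a collision invariant,
\[
\int Q(h,f_-)\psi\le\int Q(h,f_-)\varphi=\int Q(\mathsf F,f_-)\varphi=-\int Q(f_-,\mathsf F)\varphi .
\]
So the first two terms contribute at most $\int Q(f_-,\mathsf F)(\psi-\varphi)$, and $-\varphi\le\psi-\varphi\le0$.

Let $Q_1$ be the part of $Q$ with $|v'-v|\le1$, and let $Q_2^-$ be the loss term of the remaining part. The remaining gain terms have a favorable sign, and we discard them before integrating. We also write $Q_1(f_+,h)=Q_1(f_+,\mathsf F)-Q_1(f_+,f_-)$. This gives
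\[
\frac d{dt}\iint f_-\varphi\le\sum_\pm\iint\big\{|Q_1(f_\pm,\mathsf F)|+Q_2^-(f_\pm,\mathsf F)\big\}\varphi+\iint Q_1(f_+,f_-)\varphi .
\]
For the first terms we use \eqref{Qf} and Taylor's formula. For the last we use $\E(\varphi'-\varphi)=\sn^2(|v_*|^2-|v|^2)$ and $f_-\le\mathsf F$. Each term is bounded by
\[
C_{\mathsf F}\iiint(f_++f_-)_*\<v\>^{-8}r^\ga\int\min(1,\theta^2\<r\>^2)\,d\beta\;dvdv_*dx .
\]
The inner integral is $\ls\<r\>^{2s}$. By {\bf(A3)}, the whole expression is at most $C_{\mathsf F}\|F-\mathsf F\|_{L^1_2}$.

Finally, $m_2(t)\le m_2(0)$ for $F$, with equality for $\mathsf F$. Hence
\[
\|F(t)-\mathsf F(t)\|_{L^1_2}\le2\iint f_-(t)\varphi+\|F(0)-\mathsf F(0)\|_{L^1_2}.
\]
Gronwall's lemma completes the proof. \qed

\end{document}
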